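\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sT}{\mathscr T}
\newcommand{\sH}{\mathsf H}
\newcommand{\sD}{\mathsf D}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ep}{\varepsilon}
\newcommand{\near}{\mathbf 1_{\rm near}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\fl}[1]{[\![#1]\!]}
\DeclareMathOperator{\dv}{div}

\title[Non-equilibrium fluctuations in every dimension]{Non-equilibrium fluctuations and higher-order fields of non-gradient exclusion processes in every dimension}
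\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider exclusion processes with speed change on the $d$-dimensional torus, reversible for the Bernoulli measures and started from a product measure with a smooth profile. For arbitrary positive finite-range rates and in every dimension, we prove that the density fluctuation field converges to the Ornstein--Uhlenbeck process predicted by fluctuating hydrodynamics. No duality, gradient condition or smallness is assumed. We also prove pointwise conservation of local equilibrium, and we find the non-equilibrium limits of the higher-order fields of Chen and Sau. The main tool is an expansion of the semigroup in finitely many higher-order fields, which takes the place of duality.
\end{abstract}
\maketitle

\section{Introduction}

The hydrodynamic limit of a conservative lattice gas is a law of large numbers, and it is known for wide classes of reversible models, gradient or not (see e.g.\ \cite{KL,FUY}). The corresponding central limit theorem is well understood in equilibrium (\cite[\S 11]{KL}, \cite{Fu}). Out of equilibrium, one expects the fluctuations to solve the linearized hydrodynamic equation, driven by a conservative white noise \cite[Conjecture II.3.6]{Sp}. This has been proved for systems with duality and some of their perturbations (see e.g.\ \cite{DP}), for one-dimensional Ginzburg--Landau models \cite{CY}, for weakly asymmetric exclusion in $d\le3$ \cite{JM} and, recently, for gradient exclusion processes in $d\le 3$ \cite{LS}. The last paper lists dimensions $d\ge4$ and non-gradient models as open problems.

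In this article we treat both problems together, for exclusion processes which are reversible for the Bernoulli measures. Our starting point is the work of Chen and Sau \cite{CS} on higher-order fields, the empirical measures of $k$-tuples of distinct particles. For self-dual systems these fields obey closed linear equations, from which \cite{CS} derives their hydrodynamic limit and their equilibrium fluctuations. That paper proposes the same fields as a framework for non-linear systems, and names higher-order replacement lemmas as a main obstacle. We prove such a replacement, with an error smaller than any prescribed power of the size $N$ of the system.

There are three results. First, local equilibrium is conserved at every site and time, with a polynomial rate. Second, and this is the main theorem, the density fluctuation field converges in Skorokhod space to the conjectured Gaussian process. Third, the higher-order fields, centered in any number of their variables, converge to explicit polynomials of this process.

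Let us describe the argument. The methods of \cite{JM,LS} need the relative entropy with respect to a product measure to be $o(N^{d/2})$, and this is what restricts the dimension. We use entropy only in small boxes, to show that local events which are very unlikely in equilibrium stay very unlikely out of equilibrium. We then show that the semigroup turns a local function into fields of bounded order plus a remainder which decays as fast as we wish. These fields follow the heat equation, up to errors which are again local and carry no mass. The errors can therefore be fed back into the expansion, and the resulting series converges up to microscopic times $N^{2-\ep}$. On this time scale the fields of order two or more are products of almost macroscopic averages, which can be linearized. Only $N^\ep$ time steps remain.

Several ideas come from earlier work. The quantitative homogenization estimates of Funaki, Gu and Wang \cite{FGW} are an essential input. Two-scale expansions of equilibrium semigroups, chaos by chaos, were developed in \cite{GMN,GY}; Lemma \ref{lem:two} below is a variant. Local entropy production goes back to \cite{Fr}. Our Lemma \ref{lem:ent} is an entropic analogue of the $L^2$ cutoff estimates of \cite{JLQY,CCR} and of the Caccioppoli inequality of \cite{FGW}. The improvement from one scale to the next follows the pattern of \cite{AL}, and the use of atoms with cancellation is borrowed from Calder\'on--Zygmund theory. Closing a hierarchy of correlations by a priori bounds at high order is the strategy of the $v$-functions in \cite{DP}. Higher-order fields in equilibrium are studied in \cite{ACR,CS} for systems with duality, and quadratic ones in \cite{GZ} for our model.

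The paper is organized as follows. Section \ref{sec:set} introduces the particle system, the fields and the correctors. The results are stated in Section \ref{sec:main} and proved in Sections \ref{sec:le}, \ref{sec:fl} and \ref{sec:ho}. Appendices \ref{app:cor} and \ref{app:two} contain the proofs of the two lemmas of Section \ref{sec:set}.

\section{Setting and notation}\label{sec:set}

We write $\T_N=(\Z/N\Z)^d$ and $\T=\R^d/\Z^d$. Distances are taken in the maximum norm, $S^r$ is the $r$-neighborhood of a set $S$, and $B_r=\{0\}^r$. Translations are denoted by $\tau_x$ and forward differences by $\nabla_i$. A function of $\eta\in\{0,1\}^{\T_N}$ is \emph{supported} in $\Lambda$ if it depends only on $(\eta_x)_{x\in\Lambda}$.

Throughout, $N$ is large. Multiplicative constants may depend on all fixed parameters. \emph{A constant $C$ in an exponent depends only on $d$ and on the rates.} We write $x\prec y$ if $x\le C_\zeta N^\zeta y$ for every $\zeta>0$, and $O(N^{-\infty})$ for a quantity which is $O(N^{-A})$ for every $A$.

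\subsection{Interacting particle systems}
For a nearest-neighbor bond $b$, let $\eta^b$ be $\eta$ with the two values on $b$ exchanged, and let $\pi_bu(\eta)=u(\eta^b)-u(\eta)$. The generator and the semigroup are
\[
\cL=\sum_bc_b\,\pi_b\ ,\qquad P_t=e^{t\cL}\ .
\]
We assume that the rates $c_b(\eta)$ are translation covariant, of finite range, strictly positive, and independent of the two values on $b$. After a change of time unit, $c_b\ge1$. The Bernoulli measures $\nu_\rho$ are reversible. For functions of $\eta$, $\|\cdot\|_p$ is the norm of $L^p(\nu_\rho)$. With $b_i=\{0,e_i\}$, $J_i=c_{b_i}(\eta_0-\eta_{e_i})$ and $X(a)=\sum_xa_x\eta_x$, we have
\begin{equation}\label{eq:current}
\cL X(a)=\sum_{x,i}\nabla_ia(x)\,\tau_xJ_i\ .
\end{equation}
For a function $G$ on $\T$, we write $X(G)$ for $X(G(\cdot/N))$.

Let $\chi(\rho)=\rho(1-\rho)$ and let $\mathsf X$ be the formal sum $\sum_xx\,\eta_x$. The diffusion matrix is the symmetric matrix given by
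\[
2\chi(\rho)\,q\cdot D(\rho)q=\inf_{f\ \rm local}\ \sum_{j=1}^d\nu_\rho\Big[c_{b_j}\Big(\pi_{b_j}\Big(q\cdot\mathsf X+\sum_x\tau_xf\Big)\Big)^2\Big]\ .
\]
It is uniformly elliptic, and smooth by \cite{Be}. Let $\Phi$ be a primitive of $D$. The hydrodynamic equation and the adjoint of its linearization are
\begin{equation}\label{eq:pde}
\partial_t\varrho=\sum_{i,j}\partial_i\partial_j\Phi_{ij}(\varrho)\ ,\qquad \mathscr A_t=\sum_{i,j}D_{ij}(\varrho(t,\cdot))\,\partial_i\partial_j\ .
\end{equation}
For $s\le t$, $\sT_{s,t}G$ denotes the solution at time $s$ of $(\partial_s+\mathscr A_s)G_s=0$ with $G_t=G$.

We fix $T>0$ and $\varrho(0,\cdot)\in C^\infty(\T;(0,1))$. A profile is \emph{regular} if it takes values in a fixed compact interval $I\subset(0,1)$ and its $C^{10}$ norm is below a fixed constant. We choose these so that the profiles $\varrho(t,\cdot)$, $t\le T$, and their small perturbations in $C^{10}$ are regular. A \emph{regular process} starts from the product measure with a regular profile. Its law at microscopic time $t$ is $\mu_t$, and $\varrho^N_t(x)=\varrho(t/N^2,x/N)$ is the corresponding solution of \eqref{eq:pde}. Estimates are uniform over regular processes, over $t\le(T+2)N^2$ and over $\rho\in I$.

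We use the following standard facts.
\begin{itemize}
\item \emph{Parabolic theory} \cite{LSU}. Solutions with regular data are bounded in $C^9$. The operators $\sT_{s,t}$ contract the uniform norm, are bounded on Lipschitz functions, and obey Gaussian bounds together with three derivatives. If the profile at time $s$ is perturbed by $h$, then $\int G\varrho(t,\cdot)$ changes by
\begin{equation}\label{eq:diff}
\int h\,\sT_{s,t}G+O\big(\|G\|_\infty\|h\|_{C^{10}}^2\big)\ .
\end{equation}
\item \emph{Moving particles.} If a path of length $n$ joins $x$ to $y$, then $\|\pi_{\{x,y\}}u\|_2^2\le Cn\sum_{b}\|\pi_bu\|_2^2$, the sum being over the path. Hence the spectral gap in a box of side $r$, with a fixed number of particles, is at least $cr^{-2}$. For densities in a compact subset of $(0,1)$, the logarithmic Sobolev constant is at most $Cr^2$ \cite{LY}.
\item \emph{Finite speed.} If $u$ is supported in $\Lambda$, then $P_tu$ is supported in $\Lambda^{(1+t)\log^2N}$ up to a uniform error $O(N^{-\infty})\|u\|_\infty$.
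\end{itemize}

\subsection{Higher-order fields}
Let $\sum^{\ne}$ denote a sum over tuples of distinct sites. At macroscopic time $t$, write $\eta_x=\eta_x(N^2t)$ and $\bar\eta_x=\eta_x-\E\eta_x$. For exclusion processes, the $k$th-order field of \cite{CS} and its fluctuation field are
\[
\mathscr X^{(k)N}_t(G)=\frac1{N^{kd}}\sum\nolimits^{\ne}_{\bx}G(\tfrac\bx N)\prod_{i=1}^k\eta_{x_i}\ ,\qquad
\sY^{(k)N}_t=N^{d/2}\big(\mathscr X^{(k)N}_t-\E\mathscr X^{(k)N}_t\big)\ .
\]
The density fluctuation field is $\sY^N=\sY^{(1)N}$. For $1\le m\le k$ we also set
\[
\mathscr Z^{(k,m)N}_t(G)=\frac{N^{md/2}}{N^{kd}}\sum\nolimits^{\ne}_{\bx}G(\tfrac\bx N)\prod_{i\le m}\bar\eta_{x_i}\prod_{i>m}\eta_{x_i}\ .
\]

In the proofs we use fields centered at a constant density $\rho$. Let $\xi_x=(\eta_x-\rho)/\sqrt{\chi(\rho)}$, and let $\xi_\by$ or $\xi_Y$ be the product over a tuple or a set. The $\xi_Y$ form the orthonormal Walsh basis of $L^2(\nu_\rho)$. For $\phi:\T_N^k\to\R$ put
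\[
I_k\phi=\frac1{\sqrt{k!}}\sum\nolimits^{\ne}_\by\phi(\by)\,\xi_\by\ ,\qquad\text{so that}\quad\|I_k\phi\|_2\le\|\phi\|_2\ .
\]
Let $\Delta_m$ be the operator $-\sum_{i,j}D_{ij}(\rho)\nabla_j^*\nabla_i$ acting on the $m$th variable, and let $\Delta=\sum_m\Delta_m$ and $p_s=e^{s\Delta}$. Then $p_s$ is a contraction of $\ell^2$ which conserves sums. By Fourier inversion, its kernel in one variable satisfies
\begin{equation}\label{eq:kernel}
|\nabla^mp_s(x)|\le Cs^{-(d+m)/2}e^{-|x|/\sqrt s}\ ,\qquad 1\le s\le N^2\ .
\end{equation}

The field $I_k\phi$ ignores the mass of $\phi$ on the diagonals, and we shall need to restore it. Given a large scale $\ell$, let $\theta_\by$ be the product of tent functions of width $\ell$ centered at $\by$, normalized so that $\sum^{\ne}\theta_\by=1$. Set
\[
\mathsf B\phi=\sum_{\by\text{ not distinct}}\phi(\by)\,\theta_\by\ ,\qquad I^\sharp_k\phi=I_k(\phi+\mathsf B\phi)\ .
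\]
For bounded $k$ we have $\theta_\by(\mathbf z)\le C\ell^{-kd}$, and the differences of $\theta_\by(\mathbf z)$ in $\by$ or in $\mathbf z$ are at most $C\ell^{-kd-1}$.

\begin{definition}[\textsc{neutral functions and fluxes}]
A function supported in $\Lambda$ is \emph{neutral} on $\Lambda$ if it has mean zero given the numbers of particles in the connected components of $\Lambda$. A \emph{flux} is a family $F=(F_b)$ with $F_b(\eta^b)=-F_b(\eta)$. We write $\dv F=\sum_bF_b$ and $\|F\|^2=\sum_b\|F_b\|_2^2$.
\end{definition}

Neutrality does not depend on $\rho$ and is preserved when $\Lambda$ is enlarged. A divergence is neutral on any set which contains all the bonds and sites involved. We have $\cL u=\dv(c_b\pi_bu)$ and $\nu_\rho(u\dv F)=-\frac12\sum_b\nu_\rho(F_b\,\pi_bu)$. Hence, by the spectral theorem,
\begin{equation}\label{eq:smooth}
\sum_b\|\pi_bP_tu\|_2^2\le Ct^{-1}\|u\|_2^2\ ,\qquad\|P_t\dv F\|_2\le Ct^{-1/2}\|F\|\ .
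\end{equation}

\subsection{Correctors}
The next lemma is derived from \cite{FGW} in Appendix \ref{app:cor}.

\begin{lemma}[\textsc{correctors}]\label{lem:cor}
There is $\alpha>0$ such that, for every large $L$, there are a cube $\Lambda$ of side comparable to $L$ and neutral functions $\psi_1,\dots,\psi_d$ with the following properties, uniformly for $\rho$ in compact subsets of $(0,1)$. Let $\bar J_i$ and $\eta^\Lambda$ be the averages of $\tau_xJ_i$ and $\eta_x$ over $\Lambda$. For $g=D(\rho)\eta^\Lambda$, and also for $g=\Phi(\eta^\Lambda)$, there are fluxes $F_i$ with
\begin{equation}\label{eq:fd}
\bar J_i+\cL\psi_i=\sum_j(g_{ij}-\tau_{e_j}g_{ij})+\dv F_i\ ,\qquad L^d\|F_i\|^2\le CL^{-2\alpha}\ .
\end{equation}
The $\psi_i$, and in the second case the $F_i$, do not depend on $\rho$. All these functions involve only $B_L$ and are bounded by $L^C$. Finally, $\Gamma_b=\pi_b(\mathsf X+\sum_x\tau_x\psi)\in\R^d$ satisfies
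\begin{equation}\label{eq:cond}
\sum_j\nu_\rho\big[c_{b_j}\,\Gamma_{b_j}\otimes\Gamma_{b_j}\big]=2\chi(\rho)D(\rho)+O(L^{-2\alpha})\ .
\end{equation}
\end{lemma}

For a symmetric $\phi:\T_N^k\to\R$ define
\begin{align*}
\mathsf G_i(x)&=\frac k{\sqrt{k!}}\sum\nolimits^{\ne}_{\by'\text{ outside }x+B_{2L}}\nabla_i\phi(x,\by')\,\xi_{\by'}\ ,\qquad
\mathsf C\phi=\chi(\rho)^{-1/2}\sum_{x,i}\mathsf G_i(x)\,\tau_x\psi_i\ ,\\
\mathsf Z\phi&=\frac k{\sqrt{k!}}\sum\nolimits^{\ne}_{\by'}\ \sum_{z\in\by'}\Delta_1\phi(z,\by')\,\xi_{z^*}\xi_{\by'}\ .
\end{align*}
Here $\by'$ has $k-1$ entries, $\nabla_i$ acts on the first variable, and $z^*$ is the first site among $z+e_1,z+2e_1,\dots$ which is not in $\by'$. Let $\near$ be the indicator of the tuples having two entries within distance $6L$. The following lemma is proved in Appendix \ref{app:two}.

\begin{lemma}[\textsc{two-scale identity}]\label{lem:two}
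For $k,L\le N^{1/4}$ there is a flux $\mathsf F\phi$ such that
\[
\cL(I_k\phi+\mathsf C\phi)=I_k\Delta\phi+\mathsf Z\phi+\dv\mathsf F\phi\ ,
\]
and
\begin{gather*}
\|\mathsf F\phi\|\le Ck^CL^{-\alpha}\|\nabla\phi\|_2+(kL)^C\big(\|\nabla^2\phi\|_2+\|\near\nabla\phi\|_2\big)\ ,\\
\|\mathsf C\phi\|_2\le(kL)^C\|\nabla\phi\|_2\ ,\qquad\|\mathsf Z\phi\|_2\le Ck^C\|\near\nabla^2\phi\|_2\ .
\end{gather*}
Each of $\mathsf F\phi$, $\mathsf C\phi$, $\mathsf Z\phi$ is a sum over $\by$ of at most $(kL)^C$ terms. Each term is a first or second difference of $\phi$ at $\by$, times a function which is bounded by $C_kL^C$ and involves only sites within distance $C(k+L)$ of $\by$. The three bounds remain valid if the sums and the norms are restricted to any set of tuples $\by$.
\end{lemma}

\section{Main results}\label{sec:main}

In all three theorems $d\ge1$ is arbitrary, and the process starts from the product measure with marginals $\E\eta_x=\varrho(0,x/N)$.

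\subsection{Higher-order hydrodynamics and local equilibrium}

\begin{theorem}[\textsc{local equilibrium}]\label{thm:le}
There is $\delta_0>0$ such that the following holds.
\begin{enumerate}
\item[(a)] For every $k$ and every Lipschitz function $G$ on $\T^k$, with probability $1-O(N^{-\infty})$,
\[
\sup_{t\le T}\Big|\mathscr X^{(k)N}_t(G)-\int G\,\varrho(t,\cdot)^{\otimes k}\Big|\le CN^{-\delta_0}\ .
\]
\item[(b)] For every local function $u$,
\[
\sup_{t\le T}\sup_{x\in\T_N}\big|\E\,\tau_xu(\eta(N^2t))-\nu_{\varrho(t,x/N)}(u)\big|\le CN^{-\delta_0}\ .
\]
\end{enumerate}
\end{theorem}

For $k=1$, a polynomial rate in mean square is due to \cite{FGW}. Part (b) involves no average in space or in time.

\subsection{Non-equilibrium fluctuations}

\begin{theorem}[\textsc{density fluctuations}]\label{thm:fl}
The fields $\sY^N$ converge in law, in the Skorokhod space of paths from $[0,T]$ to the distributions on $\T$, to the continuous centered Gaussian process $\sY$ whose covariance, for $s\le t$, is
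\begin{align}\label{eq:cov}
\E[\sY_s(G)\sY_t(H)]={}&\int_\T\chi(\varrho(0,\cdot))\,\sT_{0,s}G\ \sT_{0,t}H\\
&+2\int_0^s\!\!\int_\T\chi(\varrho(r,\cdot))\,\nabla\sT_{r,s}G\cdot D(\varrho(r,\cdot))\nabla\sT_{r,t}H\dd r\ .\nonumber
\end{align}
The covariances of $\sY^N$ converge to \eqref{eq:cov} as well.
\end{theorem}

In other words, for a vector-valued space-time white noise $\dot{\mathscr W}$,
\[
\partial_t\sY=\sum_{i,j}\partial_i\partial_j\big(D_{ij}(\varrho)\sY\big)+\nabla\cdot\big(\sqrt{2\chi(\varrho)D(\varrho)}\,\dot{\mathscr W}\big)\ .
\]

\begin{theorem}[\textsc{higher-order fluctuations}]\label{thm:ho}
Let $G=g_1\otimes\dots\otimes g_k$ with $g_i\in C^\infty(\T)$, and write $\langle g\rangle_t=\int g\,\varrho(t,\cdot)$. Jointly with $\sY^N$, and in law in the Skorokhod space,
\begin{align*}
\sY^{(k)N}_t(G)&\Longrightarrow\sum_{i=1}^k\sY_t(g_i)\prod_{j\ne i}\langle g_j\rangle_t\ ,\\
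\mathscr Z^{(k,m)N}_t(G)&\Longrightarrow\Bigg\{\sum_{\mathcal P}\prod_{\{i,j\}\in\mathcal P}\Big(-\int g_ig_j\,\chi(\varrho(t,\cdot))\Big)\prod_{\substack{i\le m\\ i\ \rm unmatched}}\sY_t(g_i)\Bigg\}\prod_{i>m}\langle g_i\rangle_t\ ,
\end{align*}
where $\mathcal P$ runs over the partial matchings of $\{1,\dots,m\}$.
\end{theorem}

\subsubsection{Comparison with earlier results}
The first limit in Theorem \ref{thm:ho} has the tensor structure found in \cite[Theorem 2]{CS} for self-dual systems in equilibrium. The case $m=k$ corresponds to the fields of \cite{ACR}. The cases $1<m<k$ give fluctuations of the intermediate orders suggested in \cite{CS}.

As in \cite{CS}, we center by the expectation. Centering by $\varrho$ is not possible in general when $d\ge4$: already for simple exclusion the two differ by a term of order $N^{-2}$. We do not expand the expectation up to order $N^{-d/2}$. For their models in $d\le3$, the papers \cite{JM,LS} do center by the hydrodynamic profile, and they allow initial measures which are not product. These two features are not covered here.

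\section{Proof of Theorem \ref{thm:le}}\label{sec:le}

We first control block densities at the scale of their natural fluctuations. This lets us carry very unlikely events over from equilibrium. We then prove an equilibrium expansion of $P_tu$, and combine the two.

\subsection{Local entropy}
Let $\PP$ be the law of the process with any initial distribution, and let $\QQ$ be a path measure with relative entropy $H(\QQ|\PP)\le h$. By Girsanov's formula and Jensen's inequality, the one-time marginals $q_t$ of $\QQ$ satisfy
\begin{equation}\label{eq:control}
\frac{\rm d}{{\rm d}t}q_t(u)=\sum_bq_t(\lambda_{b,t}\,c_b\,\pi_bu)\ ,\qquad\int\mathfrak c_t\dd t\le h\ ,\qquad\mathfrak c_t:=\sum_bq_t\big(c_b\,\varphi(\lambda_{b,t})\big)\ ,
\end{equation}
for some functions $\lambda_{b,t}(\eta)\ge0$, where $\varphi(\lambda)=\lambda\log\lambda-\lambda+1$.

Let $f_\Lambda$ be the density with respect to $\nu_\rho$ of the marginal of $q_t$ on $\Lambda$. Put $H(\Lambda)=\nu_\rho(f_\Lambda\log f_\Lambda)$ and $\cD(\Lambda)=\sum_{b\subset\Lambda}\|\pi_b\sqrt{f_\Lambda}\|_2^2$. Both are superadditive, and each term of $\cD(\Lambda)$ increases with $\Lambda$. Let $r_c\ge1$ be such that $c_b$ is supported within distance $r_c$ of each endpoint of $b$. For a set $S$ and a scale $\sigma$, let $\Lambda_n=S^{nr_c}$ and
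\[
\sH_t=\sum_{n\ge1}\frac{e^{-n/\sigma}}\sigma H(\Lambda_n)\ ,\qquad\sD_t=\sum_{n\ge1}\frac{e^{-n/\sigma}}\sigma\cD(\Lambda_n)\ .
\]

\begin{lemma}\label{lem:ent}
There are $c,C,\sigma_0>0$ such that, for every $S$ and every $\sigma\ge\sigma_0$,
\[
\frac{\rm d}{{\rm d}t}\sH_t+c\,\sD_t\le C\sigma^{-2}\sH_t+C\mathfrak c_t\ .
\]
\end{lemma}

\begin{proof}
The inequality is meant in integrated form. We may assume $q_t>0$, by mixing with a vanishing multiple of $\nu_\rho$. Write $f_n,H_n,\cD_n$ for the objects attached to $\Lambda_n$. Then $\dot H_n=\sum_bq_t(\lambda_bc_bz_b)$ with $z_b=\pi_b\log f_n$. For every $m>0$,
\[
\lambda z\le m\varphi(\lambda)+m(e^{z/m}-1)\ .
\]
For $b\subset\Lambda_{n-1}$ take $m=2$. The last term then contributes $-\nu_\rho(c_b(\pi_b\sqrt{f_n})^2)$, and these contributions add up to at most $-\cD_{n-1}$.

For the other bonds which meet $\Lambda_n$ take $m=\sigma/C_1\ge1$, with $C_1$ to be chosen. Pair $\eta$ with $\eta^b$ in such a way that $z=z_b(\eta)\ge0$, and write $f=f_{n+1}(\eta)$ and $f'=f_{n+1}(\eta^b)$. Since $\sinh(z/2m)\le\sinh(z/2)/m$,
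\begin{align*}
m\big[f(e^{z/m}-1)+f'(e^{-z/m}-1)\big]&\le z(f-f')_++\frac4mf\,(e^{z/2}-1)^2\\
&\le m\big(\pi_b\sqrt{f_{n+1}}\big)^2+\frac8m\,\frac{f_{n+1}}{f_n}\big(\pi_b\sqrt{f_n}\big)^2\ .
\end{align*}
We have $f_{\Lambda_n\cup b}\le Cf_n$, so the mean of the last term is at most $Cm^{-1}\|\pi_b\sqrt{f_n}\|_2^2$. Relative entropy dominates the squared Hellinger distance, so
\[
\|\pi_b\sqrt{f_n}\|_2^2\le C\|\pi_b\sqrt{f_{n+1}}\|_2^2+C\big(H(\Lambda_n\cup b)-H_n\big)\ .
\]
By superadditivity of conditional entropy, the last differences add up to at most $C(H_{n+1}-H_n)$. Thus, apart from the terms containing $\varphi$,
\[
\dot H_n\le-\cD_{n-1}+Cm(\cD_{n+1}-\cD_{n-1})+Cm^{-1}(H_{n+1}-H_n)\ .
\]
Multiply by $\sigma^{-1}e^{-n/\sigma}$ and sum by parts. The second term gives at most $(C/C_1)\sD_t$, which is absorbed if $C_1$ is large. The third gives at most $C\sigma^{-2}\sH_t$. A bond receives the large value of $m$ for at most two values of $n$, so the terms containing $\varphi$ add up to at most $C\mathfrak c_t$.
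\end{proof}

\subsection{Block densities}
Partition $\T_N$ into boxes, called \emph{cells}, with sides between $r$ and $2r$. Let $T_*$ be the first time at which the average of $\eta(t)-\varrho^N_t$ over some cell exceeds $a$ in absolute value.

\begin{proposition}\label{prop:block}
There are $\beta_0,C_*>0$ such that the following holds for all $\beta\in(0,\beta_0]$ and $A>0$. If $r=\lceil N^\beta\rceil$, $h=(A+2d+3)\log N$ and $a=C_*\sqrt{h/r^d}$, then every regular process satisfies $\PP(T_*\le(T+2)N^2)\le N^{-A}$ for large $N$.
\end{proposition}

\begin{proof}
\emph{Step 1: entropy bounds.} Let $E\subset\{T_*>t\}$ satisfy $\PP(E)\ge e^{-h}$, and let $\QQ=\PP(\cdot|E)$. Suppose that $|\varrho^N_t-\rho|\le a$ on $S$. We claim that, for a large constant $M_0$ and for $M_0r\le\sigma\le CN$,
\begin{equation}\label{eq:cacc}
\sup_{t-4\sigma^2\le s\le t}\sH_s+\int_{t-4\sigma^2}^t\sD_s\dd s\le C|S|\sigma^d\omega^2\ ,\qquad\omega:=a+\sigma/N\ .
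\end{equation}
Negative times are omitted, and $C$ does not depend on $C_*\ge1$.

Cover $\Lambda_n$ by cells and condition on their particle numbers. The logarithmic Sobolev inequality bounds the conditional entropy by $Cr^2\cD(\Lambda_{n+2r})$. The entropy of the particle numbers is at most the mean of minus the logarithm of their $\nu_\rho$-probability. A cell with density $\hat\rho$ contributes at most $C\log r+Cr^d(\hat\rho-\rho)^2$ to this. On $E$, at time $s\le t$, we have $|\hat\rho-\rho|\le2a+C(n+r)/N+C(t-s)/N^2$. Since $r^da^2\ge\log N$, it follows that
\[
\sH_s\le Cr^2\sD_s+C|S|\sigma^d\omega^2\big(1+(t-s)/\sigma^2\big)^2\ .
\]
At $s=0$ the entropy inequality gives the same bound with $2h$ in place of $Cr^2\sD_0$. If $M_0$ is large, Lemma \ref{lem:ent} now yields
\[
\dot\sH_s+\tfrac c2\sD_s\le-\sigma^{-2}\sH_s+C|S|\sigma^{d-2}\omega^2\big(1+(t-s)/\sigma^2\big)^2+C\mathfrak c_s\ .
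\]
Gronwall's lemma and $h\le\sigma^d\omega^2$ give \eqref{eq:cacc}.

\emph{Step 2: reduction.} Hoeffding's inequality takes care of $T_*=0$. In a time $N^{-d}$ there are fewer than $r^{d/4}$ jumps, except with probability $O(N^{-\infty})$. By a union bound over times in $N^{-d}\Z$, cells and signs, it suffices to show that
\[
E=\Big\{T_*>t\ ,\ \pm\frac1{|Q|}\sum_{y\in Q}\big(\eta_y(t)-\varrho^N_t(y)\big)\ge\frac a2\Big\}
\]
has probability less than $e^{-h}$, for each $t$ and each cell $Q$. Suppose it does not. Fix $x\in Q$ and apply Step 1 with $S=\{x\}$ and $\rho=\varrho^N_t(x)$.

\emph{Step 3: a test function.} Let $\zeta>0$ be small. Choose $\phi_t$ smooth at scale $r$, supported in $Q^r$, with $\|\phi_t-\mathbf 1_Q/|Q|\|_2\le\zeta r^{-d/2}$. Let $\phi_s$ solve $\partial_s\phi+\sum D_{ij}(\varrho^N_s)\partial_i\partial_j\phi=0$ on the continuous torus of side $N$. Split $[0,t]$ into $O(\log N)$ intervals, on each of which $(M_0^2r^2+t-s)^{1/2}\in[\sigma,2\sigma]$. On such an interval the Gaussian bounds give, for $m\le3$,
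\[
\Big(1+\frac{|y-x|}\sigma\Big)|\nabla^m\phi_s(y)|\le C_\zeta\,\sigma^{-m}\mathsf e(y)\ ,\qquad\mathsf e(y):=\sigma^{-d}e^{-|y-x|/\sigma}\ .
\]
Fix a small exponent $\theta>0$. If $\sigma\le N^{1/2}$, use Lemma \ref{lem:cor} with $L=r^\theta$ and $g=D(\rho)\eta^\Lambda$. If $\sigma>N^{1/2}$, use it with $L=N^\theta$ and $g=\Phi(\eta^\Lambda)$. We take $\beta_0$ much smaller than $\alpha\theta$. Set
\[
Z_s=\sum_y\phi_s(y)\big(\eta_y-\varrho^N_s(y)\big)+\sum_{y,i}\nabla_i\phi_s(y)\,\tau_y\psi_i\ .
\]
By \eqref{eq:current} and \eqref{eq:fd},
\begin{align}
(\partial_s+\cL)Z_s&=V_s+\sum_{y,i}\Big[\nabla_i\phi\ \tau_y\dv F_i+\nabla_i\phi\ \tau_y(J_i-\bar J_i)+\partial_s\nabla_i\phi\ \tau_y\psi_i\Big]\ ,\label{eq:Z}\\
V_s&=\sum_y\Big[\partial_s\phi\,(\eta_y-\varrho^N_s)-\phi\,\partial_s\varrho^N_s-\sum_{i,j}\nabla^*_j\nabla_i\phi\ \tau_yg_{ij}\Big]\ .\nonumber
\end{align}

\emph{Step 4: estimates on one interval.} Superadditivity gives
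\begin{equation}\label{eq:avg}
\sum_y\mathsf e(y)H(y+B_{6L})\le CL^d\sigma^{-d}\sH_s\ ,\qquad\sum_y\mathsf e(y)\cD(y+B_{6L})\le CL^d\sigma^{-d}\sD_s\ .
\end{equation}
Let $W=1+L^{d+2\alpha}\sum_{i,b}F_{i,b}^2+\sum_j|\Gamma_{b_j}|^2$. We claim that
\begin{equation}\label{eq:W}
\int\sum_y\mathsf e(y)\,q_s(\tau_yW)\dd s\le C\sigma^2\ .
\end{equation}
For $\sigma\le N^{1/2}$ this follows from $q(W)\le2\nu_\rho(W)+2\|W\|_\infty H(B_{6L})$, because $L^C\omega^2\le1$. For $\sigma>N^{1/2}$ the spectral gap gives
\[
q(W)\le2\max_\nu\nu(W)+CL^2\|W\|_\infty\cD(B_{6L})\ ,
\]
where $\nu$ runs over the canonical measures of $B_{6L}$ whose particle number can occur under $q$. Since $L\gg r$, their densities stay in a compact subset of $(0,1)$. By Stirling's formula their marginals on $B_{4L}$ are bounded by a constant times Bernoulli measures, so $\nu(W)\le C$. Together with \eqref{eq:cacc} and \eqref{eq:avg}, this proves \eqref{eq:W}.

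For a flux involving only $\Lambda$ we have $|q(F_b)|\le\|\pi_b\sqrt{f_\Lambda}\|_2\,q(F_b^2)^{1/2}$. By Cauchy--Schwarz, \eqref{eq:cacc}, \eqref{eq:avg} and \eqref{eq:W}, the mean of the first term in the bracket of \eqref{eq:Z} has time integral $O(L^{-\alpha}\omega)$. After a summation by parts, the second term is a flux with coefficients $O(L\sigma^{-2}\mathsf e)$. It contributes $O(L^C\omega/\sigma)$ in the same way. By Pinsker's inequality and \eqref{eq:avg}, the third term contributes $O(L^C\omega/\sigma)$, and so does the corrector part of $Z_s$ at the ends of the interval.

Consider now $V_s$. If $\sigma\le N^{1/2}$, then
\[
V_s=\sum_yv_y(\eta_y-\rho)+O(\sigma^{-2}N^{-1/2})\ ,\qquad|v_y|\le C_\zeta\,\sigma^{-2}\big(L/\sigma+N^{-1/2}\big)\mathsf e(y)\ ,
\]
which contributes $O(L^C\omega/\sigma+N^{-1/2})$. If $\sigma>N^{1/2}$, summation by parts and \eqref{eq:pde} give
\[
V_s=\sum_{y,i,j}\partial_i\partial_j\phi\,\Big[\Phi_{ij}(\tau_y\eta^\Lambda)-\Phi_{ij}(\varrho^N_s)-D_{ij}(\varrho^N_s)\big(\tau_y\eta^\Lambda-\varrho^N_s\big)\Big]+O(L\sigma^{-3})\ .
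\]
On $E$ this contributes $O((a+r/L+L/N)^2+L/\sigma)$. We have $\omega\le2a$ in the first range of $\sigma$ and $\omega\le C$ in the second. With our choice of exponents, all these contributions, summed over the intervals, are $o(a)$.

\emph{Step 5: conclusion.} By \eqref{eq:control}, the derivative of $q_s(Z_s)$ contains one more term, namely $\sum_bq_s(c_b(\lambda_b-1)\pi_bZ_s)$. We use $|(\lambda-1)z|\le\varphi(\lambda)+z^2$ for $|z|\le1$, with $z=\sqrt{hr^d}\,\pi_bZ_s$. For a bond $b$ at $y$,
\[
\pi_bZ_s=\nabla\phi_s(y)\cdot\Gamma_b+O\big(L^C\sigma^{-2}\mathsf e(y)\big)\ .
\]
Hence $|z|\le1$, and \eqref{eq:W} gives $\int_0^t\sum_bq_s((\pi_bZ_s)^2)\dd s\le C_\zeta r^{-d}$. The additional term therefore contributes at most $C_\zeta\sqrt{h/r^d}$. The entropy inequality gives the same bound for the linear part of $q_0(Z_0)$. Finally, by Pinsker's inequality and \eqref{eq:cacc}, replacing $\phi_t$ by $\mathbf 1_Q/|Q|$ costs at most $C\zeta a$. Altogether,
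\[
a/2\le C\zeta a+C_\zeta\,a/C_*+o(a)\ .
\]
This is false if we take $\zeta$ small and then $C_*$ large.
\end{proof}

We draw two consequences. First take $\beta=\beta_0$ and put $\delta=\beta_0/3$. With probability $1-O(N^{-\infty})$, for all $t\le(T+2)N^2$ and all $w$ with $\|w\|_1\le1$ and $\|\nabla w\|_1\le N^{-1/2}$,
\begin{equation}\label{eq:lln}
\Big|\sum_xw_x\big(\eta_x(t)-\varrho^N_t(x)\big)\Big|\le N^{-\delta}\ .
\end{equation}
Applying this in one variable at a time proves Theorem \ref{thm:le}(a).

From now on fix a small $\ep>0$ and let $\beta=\ep/(5d)$. Call $(t,S)$ \emph{admissible} if $|S|$ is bounded by a constant and $|\varrho^N_t-\rho|=O(N^{-\ep/5})$ on $S$.

\begin{lemma}[\textsc{unlikely events}]\label{lem:rare}
For every $A$ and every bound on $|S|$ there is $A'$ such that the following holds. If $(t,S)$ is admissible and $\mathcal B$ is an event supported in $S^{N^\beta}$ with $\nu_\rho(\mathcal B)\le N^{-A'}$, then $\mu_t(\mathcal B)\le2N^{-A}$.
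\end{lemma}

\begin{proof}
Otherwise $E=\{T_*>t,\ \eta(t)\in\mathcal B\}$ has probability at least $N^{-A}$. Then \eqref{eq:cacc} with $\sigma=M_0r$ gives $-\log\nu_\rho(\mathcal B)\le H(S^r)\le C\sH_t\le C|S|C_*^2h$, and $h=O(\log N)$.
\end{proof}

Call a function \emph{null} (around $S$) if it is bounded by a power of $N$, has $L^2(\nu_\rho)$ norm $O(N^{-\infty})$, and is supported in $S^{N^\beta}$ up to a uniform error $O(N^{-\infty})$. By Lemma \ref{lem:rare}, all its moments under $\mu_t$ are $O(N^{-\infty})$ when $(t,S)$ is admissible.

\subsection{From one scale to the next}
We begin with localization. Let $u$ be polynomially bounded and supported in $\Lambda\subset S^{N^{\beta/2}}$. Let $t\le N^{\beta/2}$ and $\Lambda^{\sqrt{1+t}\log^2N}\subset\Lambda'\subset S^{N^\beta}$. Let $\Pi$ be the orthogonal projection on the functions supported in $\Lambda'$. When $u$ is neutral, we may instead project on the functions which are neutral on $\Lambda'$. In both cases $\Pi$ has norm at most $2$ in every $L^p$, and
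\begin{equation}\label{eq:loc}
P_tu-\Pi P_tu\ \text{ is null, with }L^2\text{ norm }O(N^{-\infty})\|u\|_2\ .
\end{equation}
To see this, apply Lemma \ref{lem:ent} around the set $\Lambda$, with $\QQ=\PP$, $\sigma=\sigma_0+\sqrt t$ and initial density $1+\zeta g$, and let $\zeta\to0$. If $\nu_\rho(g|\Lambda_n)=0$, we obtain $\|\nu_\rho(P_tg|\Lambda)\|_2^2\le Ce^{-n/\sigma}\|g\|_2^2$. Self-adjointness and finite speed give \eqref{eq:loc} in the first case. In the second, let $g$ be a function of the particle numbers in the components of $\Lambda'$. Then $\nu_\rho(ug)=0$. The derivative of $\nu_\rho(g\,P_su)$ involves $\pi_bP_su$ only for bonds leaving $\Lambda'$, and these terms are $O(N^{-\infty})$ by the estimate just proved.

Below we write $\bar r=r\log^3N$. We set $\iota=1$ when $u$ is assumed to be neutral, and $\iota=0$ otherwise. A \emph{dipole} is the difference of the indicators of two neighboring points of $\T_N^k$. The \emph{weight} of a linear combination, or of an integral, is the total variation of its coefficients.

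\begin{lemma}[\textsc{one step}]\label{lem:step}
There is $\alpha_1>0$, depending only on $d$ and on the rates, such that the following holds. Fix $K\ge0$, $c>0$ and a bound on $|S|$. Suppose that $N^c\le\ell\le r$, $N^c\le M$, $Mr\le N^{\beta/5}$ and $M^{1+(K+1)d/2}\le r^{\alpha_1}$. If $u$ is polynomially bounded and supported in $S^{\bar r}$, then
\[
P_{r^2+M^2r^2}\,u=w+u'+\text{null}\ ,\qquad w=\sum_{k=0}^KI_k^\sharp\big(p_{M^2r^2}\phi^k\big)\ .
\]
Here $\phi^0=\nu_\rho(u)$, and $\phi^k$ is symmetric and supported in $(S^{2\bar r})^k$, with $\|\phi^k\|_2\le\|u\|_2$. The function $u'$ is supported in $S^{M\bar r}$, and
\[
\|u'\|_2\prec M^{-\iota-(K+1)d/2}\|u\|_2\ ,\qquad\|u'\|_p\le4\|u\|_p+2\|w\|_p\quad(1\le p\le\infty)\ .
\]
If $\iota=1$, then $u'$ is neutral and $\phi^k$ is a combination of dipoles of weight $\prec r^{1+kd/2}\|u\|_2$.
\end{lemma}

\begin{proof}
Normalize $\|u\|_2=1$ and put $t=M^2r^2$. Let $v=\Pi P_{r^2}u$, with $\Pi$ attached to $\Lambda=S^{2\bar r}$. Write $v=\sum_Y\hat v(Y)\xi_Y=\sum_kI_k\phi^k$, with $\phi^k$ symmetric and zero on the diagonals. By \eqref{eq:smooth} and \eqref{eq:loc}, $\sum_b\|\pi_bv\|_2^2\le Cr^{-2}$.

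\emph{Step 1: $v$ has low degree and regular kernels.} For $x\in\Lambda$ there is $y=x+ne_1\notin\Lambda$ with $n\le C\bar r$, and then $\sum_{Y\ni x}\hat v(Y)^2=\frac12\|\pi_{\{x,y\}}v\|_2^2$. Moving particles and summing over $x$, we find
\begin{equation}\label{eq:deg}
\sum_Y|Y|\,\hat v(Y)^2\le C\bar r^2\sum_b\|\pi_bv\|_2^2\prec1\ .
\end{equation}
Let $\bar P$ be the semigroup of $\sum_b\pi_b$. Then $\|v-\bar P_rv\|_2^2\le C/r$, and $\bar P$ acts on the sets $Y$ as simple exclusion. Start this process from a set of size $k$. By negative correlation \cite[Proposition VIII.1.7]{Li}, it contains two neighbors at time $r$ with probability at most $Ck^2r^{-d/2}$. By Jensen's inequality, the sum of $\hat v(Y)^2$ over the sets of size $k$ containing two neighbors is thus at most $Ck^2r^{-1/2}$. These sets account for the differences of $\phi^k$ at the diagonals, so $\|\nabla\phi^k\|_2^2\le Ck^3r^{-1/2}$. With $s_0=r^{1/4}$ we get
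\begin{equation}\label{eq:reg}
\|\phi^k-p_{s_0}\phi^k\|_2\le Ck^{3/2}r^{-1/8}\ .
\end{equation}

\emph{Step 2: homogenization.} Let $\phi_s=p_s\phi^k$. By \eqref{eq:kernel}, and by Cauchy--Schwarz in one variable,
\[
\|\nabla^m\phi_s\|_2\le Ck^Cs^{-m/2}\ ,\qquad\|\near\nabla^m\phi_s\|_2\le(kL)^Cs^{-m/2-d/4}\qquad(m\le3)\ .
\]
By Lemma \ref{lem:two}, $\tilde v_s=I_k\phi_s+\mathsf C\phi_s$ satisfies $(\cL-\partial_s)\tilde v_s=\dv\mathsf F\phi_s+\mathsf Z\phi_s-\mathsf C\Delta\phi_s$. The energy estimate gives
\begin{align*}
\|P_t\tilde v_{s_0}-\tilde v_{s_0+t}\|_2&\le C\Big(\int_{s_0}^{s_0+t}\|\mathsf F\phi_s\|^2\dd s\Big)^{1/2}+C\int_{s_0}^{s_0+t}\|\mathsf Z\phi_s-\mathsf C\Delta\phi_s\|_2\dd s\\
&\prec k^CL^{-\alpha}+(kL)^Cs_0^{-1/4}\ .
\end{align*}
Let $L$ be a small power of $r$, and let $K'$ be a much smaller power. Use \eqref{eq:deg} for $k>K'$, and \eqref{eq:reg} together with the last bound for $k\le K'$. Also $\|\mathsf B\phi_t\|_2\le C\|\near\phi_t\|_2$ for $k\le K$. For some $\alpha_1>0$ we obtain
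\[
\Big\|P_tv-w-\sum_{K<k\le K'}I_k(p_t\phi^k)\Big\|_2\le r^{-\alpha_1}\ .
\]

\emph{Step 3: decay.} In one variable, $p_t$ restricted to $\ell^2(\Lambda)$ has norm at most $Ct^{-d/4}|\Lambda|^{1/2}$. Hence $\|p_t\phi^k\|_2\le(CM^{-d/2}\log^{2d}N)^k$.

If $\iota=1$, then $v$ is neutral, so $\phi^k$ has sum zero on every product of components of $\Lambda$. These components have diameter $O(\bar r)$, and $\|\phi^k\|_1\prec r^{kd/2}$ for bounded $k$. This gives the representation by dipoles. By \eqref{eq:kernel}, it also gives $\|p_t\phi^k\|_2\prec M^{-1-kd/2}$ for $k\le K+2$. In both cases we conclude that $\|P_tv-w\|_2\prec M^{-\iota-(K+1)d/2}$.

Set $u'=\Pi(P_tv-w)$, with $\Pi$ now attached to $S^{M\bar r}$. By \eqref{eq:loc}, it remains to check that $w-\Pi w$ is null. The map $\phi\mapsto(1+\mathsf B)p_t\phi$, followed by restriction to distinct tuples, conserves sums. Up to $O(N^{-\infty})$, it moves mass by at most $2Mr\log^2N$. So, up to $O(N^{-\infty})$, $w$ is supported in $S^{M\bar r}$ and, if $\iota=1$, its kernels have sum zero on the products of components of this set. This is what we need.
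\end{proof}

\subsection{Comparison with equilibrium}
The next proposition contains Theorem \ref{thm:le}(b).

\begin{proposition}\label{prop:comp}
There is $\delta'>0$, depending on $\ep$ but not on the bound on $|S|$, such that the following holds for admissible $(t,S)$, for $|u|\le1$ and for every $A$.
\begin{enumerate}
\item[(i)] If $u$ is supported in $S^{N^{\beta/10}}$, then $|\mu_t(u)|\prec\|u\|_2+N^{-A}$.
\item[(ii)] If $u$ is supported in $S^{N^{\beta/20}}$, then $|\mu_t(u)-\nu_\rho(u)|\le CN^{-\delta'}$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $S^{N^{2\beta/3}}$, the density of $\mu_0$ with respect to $\nu_\rho$ is $1+O(N^{-\beta/3})$ whenever $(0,S)$ is admissible. For $t\le N^{\beta/2}$, both claims therefore follow from $\mu_t(u)=\mu_0(P_tu)$ and finite speed. Let $t>N^{\beta/2}$.

(i) Apply Lemma \ref{lem:step} to $u$, then to $u'$, and so on. Start from $r=\ell=N^{\beta/10}$, with $M$ a small power of $N$, and stop when the scale exceeds $N^{\beta/8}$. The number of steps is bounded. Up to $O(N^{-\infty})$, $\mu_t(u)$ is the sum of the means, at earlier times, of the polynomials $w$ and of the last remainder $u^*$.

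Each $w$ has degree at most $K$. By hypercontractivity \cite[\S 10]{OD}, $\|w\|_p\le C_p\|w\|_2\prec\|u\|_2$ for all $p<\infty$. Markov's inequality and Lemma \ref{lem:rare} then bound the mean of $|w|$ as required.

It also follows that $\|u^*\|_p\prec1$ for all $p<\infty$. By Lemma \ref{lem:rare}, the event $\{|u^*|>N\}$ thus contributes $O(N^{-\infty})$. Moreover $\|u^*\|_2\prec N^{-\beta Kd/80}$. The exponent $A'$ of Lemma \ref{lem:rare} does not depend on $K$, since $S$ has not changed. For $K$ large, the event $\{|u^*|>N^{-A}\}$ therefore has probability $O(N^{-A-1})$.

(ii) Apply Lemma \ref{lem:step} once, with $K=0$, $r=N^{\beta/20}$ and $M$ a small power of $r$. Then $w=\nu_\rho(u)$, $|u'|\le6$ and $\|u'\|_2\prec M^{-d/2}$. Now apply (i) to $u'$.
\end{proof}

\section{Proof of Theorem \ref{thm:fl}}\label{sec:fl}

We expand the semigroup up to the time $\ft=N^{2-\ep}$ (Section \ref{sec:exp}). We then bound moments and linearize the drift (Section \ref{sec:mom}), identify the noise (Section \ref{sec:mart}) and prove tightness (Section \ref{sec:tight}).

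The parameters are chosen in the following order. Let $\delta$ be as in \eqref{eq:lln}, and let $\kappa=\delta/(100d)$ and $A=10d+10$. Let $\ep$ be any number which is small enough compared with $\kappa$. Let $R=N^\gamma$, with $\gamma$ small compared with $\beta$ and $\delta'$. Choose $K$ such that $R^{Kd/4}\ge N^{4A+20}$, and let $\ell=R^{1/(Kd+3)}$. Finally let $M=\ell^{1/m}$, where the integer $m$ is large enough for Lemma \ref{lem:step} to apply. Put $r_n=\ell M^n$, and define $n_*$ by $r_{n_*}=R$.

\subsection{Expansion in higher-order fields}\label{sec:exp}

\begin{definition}[\textsc{atoms}]
An \emph{atom} of level $n\le n_*$, with a set $S$ of at most $K$ \emph{centers}, is a function $u$ supported in $S^{\bar r_n}$ such that
\[
\|u\|_\infty\le R\ ,\qquad\|u\|_2\le M^{-n(\iota+Kd/2)}\ ,
\]
with $\iota=0$. It is a \emph{neutral atom} if it is neutral and this holds with $\iota=1$.
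\end{definition}

Monomials $\xi_\by$ of degree at most $K$ and fixed local functions are bounded multiples of atoms. The current $J_i$ is a bounded multiple of a neutral atom.

Call $f$ \emph{negligible} if $\|f\|_{L^4(\mu_t)}\le N^{-A}$ for every regular process and every $t\le(T+1)N^2$ with $|\varrho^N_t(0)-\rho|\le N^{-\ep/4}$.

\begin{proposition}[\textsc{higher-order replacement}]\label{prop:exp}
Let $u$ be an atom with centers in $B_{2N^{1-\ep/3}}$, and let $s\le\ft$. Then $P_su-U_s$ is negligible, where
\[
U_s=\sum_{k=0}^KI_k\phi^k+U'_s
\]
and $U'_s$ is a combination of atoms. All terms are supported within distance $N^{1-2\ep/5}$ of the centers of $u$, and
\begin{equation}\label{eq:exp}
\|\phi^k\|_1\le\frac{R^C}{(1+s)^{\iota/2}}\ ,\qquad\|\nabla\phi^k\|_1+\operatorname{weight}(U'_s)\le\frac{R^C}{(1+s)^{(1+\iota)/2}}\ .
\end{equation}
\end{proposition}

\begin{proof}
We shall discard null functions, uniformly small functions, and atoms of level $n_*$ of total weight at most $N^2$. Each may be acted on by some $P_{s'}$ with $s'\le\ft$. Their sum is negligible. Indeed $\|P_{s'}f\|_{L^4(\mu_t)}\le\|f\|_{L^4(\mu_{t+s'})}$, all sets of centers which occur are admissible, and Proposition \ref{prop:comp}(i) bounds the fourth moment of an atom of level $n_*$ by $R^4N^{-4A-20}$.

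\emph{Step 1: an atom produces fields.} Apply Lemma \ref{lem:step} repeatedly. An atom of level $n$ produces fields $I_k^\sharp(p_{s_0}\phi)$ with $s_0=r_{n+1}^2\in[\ell^2,R^2]$. Since $r_n^{\iota+kd/2}M^{-n(\iota+Kd/2)}\le\ell^{\iota+kd/2}$, we have:
\begin{equation}\label{eq:mass}
\text{$\phi$ is a combination of point masses ($\iota=0$) or dipoles ($\iota=1$) of weight $\prec\ell^{\iota+kd/2}$.}
\end{equation}
In particular $\|w\|_\infty\le R$. So the remainder $u'$ is a multiple $\prec1$ of an atom of level $n+1$, with the same $\iota$. We discard it when the level reaches $n_*$, which happens within a time $O(R^2)$. During a step, by \eqref{eq:loc}, the current remainder is a multiple at most $R$ of an atom of the next level, plus a null function.

\emph{Step 2: a field produces small neutral atoms.} Let $\phi$ satisfy \eqref{eq:mass}, and let $\phi_s=p_s\phi$ for $s\ge s_0$. Partition $\T_N^k$ into products $Q$ of boxes of side comparable to $\ell$, and put $\|g\|_*=\sum_Q\|\mathbf 1_Qg\|_2$. Let $L$ be a small power of $\ell$. By \eqref{eq:kernel},
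\begin{equation}\label{eq:star}
\|\nabla^m\phi_s\|_*\prec\Big(\frac\ell{\sqrt s}\Big)^\iota s^{-m/2}\ ,\qquad
\|\near\nabla^m\phi_s\|_*\prec\Big(\frac L\ell\Big)^{d/2}\Big(\frac\ell{\sqrt s}\Big)^{d+\iota}s^{-m/2}\ .
\end{equation}
Set $W_s=I^\sharp_k\phi_s+\mathsf C\phi_s$. By Duhamel's formula and Lemma \ref{lem:two},
\begin{gather}
P_{s-s_0}I^\sharp_k\phi_{s_0}=W_s-P_{s-s_0}\mathsf C\phi_{s_0}+\int_{s_0}^sP_{s-s'}(\cL-\partial_{s'})W_{s'}\dd s'\ ,\nonumber\\
(\cL-\partial_s)W_s=\dv\mathsf F\phi_s+\cL I_k\mathsf B\phi_s-\mathsf C\Delta\phi_s+\big(\mathsf Z\phi_s-I_k\mathsf B\Delta\phi_s\big)\ .\label{eq:source}
\end{gather}
The function $W_s$ has the form required of $U_s$. Indeed, $\phi_s$ obeys \eqref{eq:exp}, and $W_s-I_k\phi_s$ is a combination of atoms of weight at most $L^C\|\nabla\phi_s\|_1+C\|\near\phi_s\|_1$.

We split each term of \eqref{eq:source} according to the box $Q$ which contains $\by$. The first two terms are divergences. The norms of the corresponding fluxes, divided by $\ell$, add up to at most a constant times
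\[
\ell^{-1}L^{-\alpha}\|\nabla\phi_s\|_*+\ell^{-1}L^C\big(\|\nabla^2\phi_s\|_*+\|\near\nabla\phi_s\|_*\big)+\ell^{-2}\|\near\phi_s\|_*\ .
\]
The pieces of the third term are neutral because the $\psi_i$ are. Their $L^2$ norms add up to at most $L^C\|\nabla^3\phi_s\|_*$.

For the fourth term, symmetry gives $I_k\mathsf B\Delta\phi=k\sum_\by\Delta_1\phi(\by)\,I_k\theta_\by$, where $\by=(z,\by')$ runs over the tuples which are not distinct. If $\by'$ is distinct, we pair this term with the corresponding term of $\mathsf Z\phi$. The difference $\xi_{z^*}\xi_{\by'}/\sqrt{k!}-I_k\theta_\by$ is neutral. If $\by'$ is not distinct, then $z$ runs over all of $\T_N$, and we sum by parts in $z$. This produces the neutral functions $I_k(\theta_{(z+e_j,\by')}-\theta_{(z,\by')})$. By Young's inequality, the $L^2$ norms of all these pieces add up to at most
\[
C\|\near\nabla^2\phi_s\|_*+C\ell^{-1}\|\near\nabla\phi_s\|_*\ .
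\]

By \eqref{eq:star}, there is $\alpha_2>0$ such that each of the three totals is
\begin{equation}\label{eq:rate}
\prec\ell^{-\alpha_2}\,\ell^{-2}\big(\ell/\sqrt s\big)^{1+\iota}\ .
\end{equation}
By Cauchy--Schwarz, the uniform norm of a piece is at most $L^C\ell^{2+Kd/2}\le R$ times its share in these totals. Hence the pieces of the last two terms are multiples of neutral atoms of level $0$, centered at the boxes which form $Q$. We let the divergences evolve for a time $\ell^2$. By \eqref{eq:smooth} and \eqref{eq:loc}, they are then multiples of neutral atoms of level $0$ as well. In all cases the total weight obeys \eqref{eq:rate}. While they wait, the divergences are multiples of ordinary atoms, with a weight larger by a factor at most $R$. In the same way, $\mathsf C\phi_{s_0}$ is a combination of neutral atoms of weight $\prec L^C/\ell$. We discard all $\by$ farther than $\sqrt\ft\log^2N$ from the support of $\phi$, at a cost $O(N^{-\infty})$.

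\emph{Step 3: iteration.} Up to discarded terms, Steps 1 and 2 show that
\begin{equation}\label{eq:renew}
P_su=U^0_s+\int_{s'\le s}P_{s-s'}\tilde u\ \mathfrak m({\rm d}s',{\rm d}\tilde u)\ .
\end{equation}
Here $U^0_s$ has the form required of $U_s$, and the $\tilde u$ are \emph{neutral} atoms. By \eqref{eq:rate}, the weight which $\mathfrak m$ gives to $s'\in[jR^2,(j+1)R^2]$ is
\[
\prec\ell^{-\alpha_2}R^{1-\iota}(1+j)^{-(1+\iota)/2}\ .
\]
Substitute \eqref{eq:renew}, now with $\iota=1$, for each $P_{s-s'}\tilde u$, and repeat. For $a,b\in[0,1]$ and $n\le N^2$,
\[
\sum_{j\le n}(1+j)^{-a}(1+n-j)^{-b}\prec(1+n)^{1-a-b}\ .
\]
So the contribution of every generation obeys \eqref{eq:exp}, and each new generation gains a factor $\prec\ell^{-\alpha_2}$. After a bounded number of generations, what remains is uniformly smaller than $N^{-A-1}$, and we discard it. Each generation enlarges the supports by at most $2\sqrt\ft\log^2N$.
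\end{proof}

We record three consequences. First, \eqref{eq:exp} gives
\begin{equation}\label{eq:grad}
\sum_b\|\pi_bU_s\|_\infty\le R^C(1+s)^{-(1+\iota)/2}\ .
\end{equation}

Second, negligible terms can be ignored under $\pi_b$ too. In a time $N^{-d}$, a given bond is the only one exchanged with probability at least $cN^{-d}$. Hence $\mu_t(\eta^b)\le CN^d\mu_{t+N^{-d}}(\eta)$, and the value of $A$ absorbs this loss as well as all the sums below.

Third, let $\vartheta$ be an even probability kernel, smooth at scale $N^{1-\kappa}$ and supported in $B_{N^{1-\kappa}}$. For $s=\ft$, convolution with $\vartheta^{\otimes k}$ changes $\phi^k$ by at most $CN^{1-\kappa}\|\nabla\phi^k\|_1\le N^{C\ep-\kappa}$ in $\ell^1$. The mass of the smoothed kernel on the diagonals is smaller still. Therefore
\begin{equation}\label{eq:poly}
P_\ft u=\mathcal Q(\vartheta*\eta)+U'+\text{negligible}\ .
\end{equation}
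Here $\mathcal Q$ is a polynomial of degree at most $K$ whose coefficients have weight at most $N^{C\ep}$, and $U'$ is a combination of atoms of weight at most $N^{C\ep-\kappa}$.

\subsection{Moments and linearization}\label{sec:mom}
From now on $\mu_t$ refers to the process of Theorem \ref{thm:fl}. Put
\[
\fl f_t=N^{-d/2}\|f-\mu_t(f)\|_{L^4(\mu_t)}\ ,\qquad\Sigma=1+\sup\big\{\fl{X(a)}_t:\ t\le TN^2,\ |a|\le1\big\}\ .
\]

Polynomials of almost macroscopic averages can be linearized. Let $\mathcal Q$ be as in \eqref{eq:poly}, let $|a|\le1$, and let $\mathcal G(m)=\sum_xa_x\mathcal Q(\tau_xm)$. On $[0,1]^{\T_N}$, both $|\partial_y\mathcal G|$ and $\sum_z\sup|\partial_y\partial_z\mathcal G|$ are at most $N^{C\ep}$. Let $m=\mu_t(\vartheta*\eta)$. Each coordinate of $\vartheta*\eta-m$ has $L^4(\mu_t)$ norm at most $CN^{\kappa d-d/2}\Sigma$. By \eqref{eq:lln}, it is $O(N^{-\delta})$ outside an event of probability $O(N^{-\infty})$, and $m-\vartheta*\varrho^N_t=O(N^{-\delta})$. Taylor's formula at $m$ gives
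\begin{equation}\label{eq:taylor}
\fl{\mathcal G(\vartheta*\eta)-X(a')}_t\le N^{C\ep+\kappa d-\delta}\,\Sigma\le N^{-\kappa}\Sigma\ ,\qquad a':=\vartheta*\partial\mathcal G(\vartheta*\varrho^N_t)\ .
\end{equation}
Moreover $|a'|\le N^{C\ep}$ and $|\nabla a'|\le N^{C\ep+\kappa-1}$.

\begin{lemma}\label{lem:atoms}
Let $t\le TN^2$ and $\rho=\varrho^N_t(x_0)$. Let $u$ be an atom with centers in $B_{N^{1-\ep/3}}$, and let $f=\sum_xa_x\tau_xu$, where $|a|\le1$ is supported in $x_0+B_{N^{1-\ep/3}}$. Then $\fl f_t\le N^{C\ep}\Sigma$, and for $s\le\min(t,\ft)$
\begin{equation}\label{eq:noise}
\big\|f(\eta(t))-P_sf(\eta(t-s))\big\|_{L^4(\PP)}\le N^{d/2+C\ep}\ .
\end{equation}
If $t\le\ft$, then $\fl f_t\le N^{C\ep}$.
\end{lemma}

\begin{proof}
The variable in \eqref{eq:noise} is the final value of a martingale which jumps by $\pi_bP_{s'}f$ when $b$ is exchanged at time $t-s'$. By \eqref{eq:grad}, up to negligible terms,
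\[
|\pi_bP_{s'}f|\le\sum_x\|\pi_{b-x}U_{s'}\|_\infty\le R^C(1+s')^{-1/2}\ .
\]
Now use the Burkholder--Rosenthal inequality, which bounds the fourth moment of a martingale by the second moment of its predictable quadratic variation plus the mean sum of the fourth powers of its jumps. This gives \eqref{eq:noise}.

Flipping one site changes $\sum_xa_x\tau_xU_s$ by at most $R^C$. For $t\le\ft$, the bounded differences inequality for the product measure $\mu_0$ gives $\fl{P_tf}_0\le R^C$, and the last claim follows.

For $t>\ft$, combine \eqref{eq:noise}, \eqref{eq:poly} and \eqref{eq:taylor}:
\[
\fl f_t\le N^{C\ep}\Sigma+N^{C\ep-\kappa}\sup_{\tilde u}\fl{\textstyle\sum_xa_x\tau_x\tilde u}_{t-\ft}\ .
\]
The supremum is over atoms whose centers are within distance $2N^{1-2\ep/5}$ of those of $u$. We can repeat this a bounded number of times with the same $\rho$, since the profile changes by $O(N^{-\ep/3})$ over the region involved. We stop when the time drops below $\ft$, or when the accumulated factor beats the trivial bound $2RN^{d/2}$.
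\end{proof}

For a sum over the whole torus, we cut $\T_N$ into at most $N^{C\ep}$ blocks of diameter $N^{1-\ep/3}$. On each block we use the preceding results with the local value of $\rho$. In the rest of this section the times in $\sT_{s,t}$ are microscopic.

\begin{lemma}[\textsc{linearization}]\label{lem:lin}
Let $t+\ft\le TN^2$. For every $|a|\le1$ there is $a'$, with $|a'|\le N^{C\ep}$ and $|\nabla a'|\le N^{C\ep+\kappa-1}$, such that
\[
\fl{P_\ft X(a)-X(a')}_t\le N^{C\ep-\kappa}\,\Sigma\ .
\]
If $a=G(\cdot/N)$ and $G$ has Lipschitz constant $O(N^\kappa)$, one can take $a'=\sT_{t,t+\ft}G(\cdot/N)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:poly} to $u=\eta_0$ on each block. The first claim follows from \eqref{eq:taylor}, and from Lemma \ref{lem:atoms} applied to the atoms of $U'$.

To identify $a'$ we perturb the profile. Let $h\ge0$ be a smooth bump on $\T$, with height $N^{-\delta/2}$, radius $N^{-2\kappa}$ and arbitrary center. Then $\|h\|_{C^{10}}\le CN^{20\kappa-\delta/2}$. Write $h_y=h(y/N)$, and let $\nu^h$ and $\nu^0$ be the product measures with profiles $\varrho^N_t+h$ and $\varrho^N_t$. Both are initial laws of regular processes. We compute
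\[
\Xi=\nu^h(P_\ft X(G))-\nu^0(P_\ft X(G))
\]
in two ways. By \eqref{eq:lln} and \eqref{eq:diff},
\[
\Xi=\sum_yh_y\,\sT_{t,t+\ft}G(y/N)+O(N^{d+40\kappa-\delta})\ .
\]
On the other hand, \eqref{eq:poly} applies under both measures. Coupling them site by site gives $\sum_x|\nu^h(\tau_x\tilde u)-\nu^0(\tau_x\tilde u)|\le R^C\sum_yh_y$ for every atom $\tilde u$. We treat the polynomial part by \eqref{eq:lln} and Taylor's formula, and find
\[
\Xi=\sum_yh_y\big(a'_y+O(N^{C\ep-\kappa})\big)+O(N^{d+C\ep-\delta})\ .
\]
Now $\sum_yh_y\ge cN^{d-2\kappa d-\delta/2}$ and $(41+2d)\kappa\le\delta/2$. Also, $a'$ and $\sT_{t,t+\ft}G$ vary by at most $N^{C\ep-\kappa}$ on the support of $h$. Hence they differ uniformly by at most $N^{C\ep-\kappa}$, and the definition of $\Sigma$ finishes the proof.
\end{proof}

We can now bound $\Sigma$. Go back in time by steps of length $\ft$, using \eqref{eq:noise} and Lemma \ref{lem:lin} at each step. After the first step the coefficient is $N^{C\ep}G(\cdot/N)$, with $|G|\le1$ and Lipschitz constant $O(N^\kappa)$. From then on it is propagated by $\sT$, which preserves these two bounds. When the time drops below $\ft$, use the last claim of Lemma \ref{lem:atoms}. There are $O(N^\ep)$ steps, so
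\[
\Sigma\le N^{C\ep}+N^{C\ep-\kappa}\,\Sigma\ .
\]
Thus $\Sigma\le2N^{C\ep}$. Since $\Sigma$ does not depend on $\ep$, which is arbitrarily small,
\begin{equation}\label{eq:Sigma}
\Sigma\prec1\ .
\end{equation}

Write $Y_t=\sY^N_{t/N^2}$ and $t_j=j\ft$. For $G$ in a bounded subset of $C^\infty(\T)$, Lemma \ref{lem:lin} and \eqref{eq:Sigma} give
\begin{equation}\label{eq:onestep}
Y_{t_{j+1}}(G)=Y_{t_j}(\sT_{t_j,t_{j+1}}G)+\mathscr M_j(G)+O_{L^4}(N^{-\kappa/2})\ ,
\end{equation}
where
\[
\mathscr M_j(G)=N^{-d/2}\big[X(G)(\eta(t_{j+1}))-P_\ft X(G)(\eta(t_j))\big]\ .
\]
The errors in \eqref{eq:onestep}, summed over all $j$, tend to zero.

\subsection{Martingales}\label{sec:mart}
The variable $\mathscr M_j(G)$ is the increment of a martingale which jumps by $N^{-d/2}\pi_bP_sX(G)$ when $b$ is exchanged at time $t_{j+1}-s$. In the next lemma $L$ is fixed, independently of $N$, and $\Gamma_b$ is as in Lemma \ref{lem:cor}.

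\begin{lemma}\label{lem:jump}
Uniformly in $t\le TN^2$, $s\le\ft$ and $b=\{x,x+e_j\}$, we have $\|N\pi_bP_sX(G)\|_{L^4(\mu_t)}\le R^C$. If moreover $s\ge N$, then
\[
\big\|N\pi_bP_sX(G)-\nabla G(x/N)\cdot\Gamma_b\big\|_{L^2(\mu_t)}\le CL^{-\alpha}+o(1)\ .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:current}, with $a=G(\cdot/N)$,
\begin{equation}\label{eq:duh}
P_sX(G)=X(G)+\int_0^s\sum_{y,i}\nabla_ia(y)\,\tau_yP_{s'}J_i\dd s'\ .
\end{equation}
Apply Proposition \ref{prop:exp} to $J_i$, with $\iota=1$. For $|y-x|>N^{1-\ep/3}$ use the density $\varrho^N_t(y)$; the main term then does not involve $b$. For the other $y$ use $\rho=\varrho^N_t(x)$, and call the main term $U^i_{s'}$. By \eqref{eq:grad}, replacing $N\nabla_ia(y)$ with $\partial_iG(x/N)$ costs at most $R^CN^{-\ep/3}$. Hence $N\pi_bP_sX(G)=\nabla G(x/N)\cdot\Theta+o(1)$ in $L^4(\mu_t)$, where
\[
\Theta_i=\pi_b\Big(\mathsf X_i+\int_0^s\sum_y\tau_yU^i_{s'}\dd s'\Big)\ .
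\]
By \eqref{eq:exp}, $\Theta$ is a combination, of weight at most $R^C$, of functions which are bounded by one and supported in sets $S^{2\bar R}$, with $|S|\le K+1$ and $(t,S)$ admissible. This proves the first claim. The function $|\Theta-\Gamma_b|^2$ has the same structure, with twice as many centers. By Proposition \ref{prop:comp}(ii), its means under $\mu_t$ and $\nu_\rho$ differ by at most $R^CN^{-\delta'}=o(1)$.

It remains to work in equilibrium. The stationary process is regular, so under $\nu_\rho$ we may replace $U^i_{s'}$ by $P_{s'}J_i$ in $\Theta$. Let $\Psi_i=\sum_y\tau_y\psi_i$. Summing \eqref{eq:fd} over all translations gives $\sum_y\tau_yJ_i+\cL\Psi_i=\dv\bar F$, with $\|\bar F\|^2\le CN^dL^{-2\alpha}$. Therefore
\[
z:=\int_0^sP_{s'}\sum_y\tau_yJ_i\dd s'-\Psi_i=\int_0^sP_{s'}\dv\bar F\dd s'-P_s\Psi_i\ .
\]
By the spectral theorem,
\[
\sum_{b'}\|\pi_{b'}z\|_2^2\le C\|\bar F\|^2+Cs^{-1}\|\Psi_i\|_2^2\le CN^d\big(L^{-2\alpha}+L^C/s\big)\ .
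\]
Since $z$ is translation invariant, $\|\pi_bz\|_2\le CL^{-\alpha}+o(1)$.
\end{proof}

Take finitely many grid times $t^{(i)}\in\ft\Z$, with $t^{(i)}/N^2$ convergent, and smooth functions $G^{(i)}$. Let $G_s=\sum_i\mathbf 1_{\{s\le t^{(i)}\}}\sT_{s,t^{(i)}}G^{(i)}$. Summing \eqref{eq:onestep} gives
\begin{equation}\label{eq:mild}
\sum_iY_{t^{(i)}}(G^{(i)})=Y_0(G_0)+\sum_j\mathscr M_j(G_{t_{j+1}})+o_{L^4}(1)\ .
\end{equation}
Let $\mathscr M^L$ be the martingale which jumps by $N^{-1-d/2}\nabla G_s(x/N)\cdot\Gamma_b$ when $b=\{x,x+e_j\}$ is exchanged at time $s$. By Lemma \ref{lem:jump}, its final value is within $CL^{-\alpha}+o(1)$ of the sum over $j$ in \eqref{eq:mild}, in $L^2$.

The jumps of $\mathscr M^L$ tend to zero uniformly. Its predictable quadratic variation is a space-time average of fixed local functions. The variance of this average tends to zero by Lemma \ref{lem:atoms}, and its mean converges by Theorem \ref{thm:le}(b). By \eqref{eq:cond}, the limit is
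\[
2\iint\chi(\varrho)\,\nabla G_s\cdot D(\varrho)\nabla G_s+O(L^{-2\alpha})
\]
in macroscopic variables. By the martingale central limit theorem, $\mathscr M^L$ converges to a continuous Gaussian martingale which is independent of the initial field. The initial field $Y_0(G_0)$ is a sum of independent variables. Letting $N\to\infty$ and then $L\to\infty$, we obtain the convergence of the finite-dimensional distributions and of the covariances to those of $\sY$, along grid times. We also obtain
\begin{equation}\label{eq:second}
\sup_j\|Y_{t_j}(G)\|_{L^2(\PP)}\le C\ ,
\end{equation}
uniformly for $G$ in bounded subsets of $C^\infty(\T)$.

\subsection{Tightness}\label{sec:tight}
By Mitoma's criterion \cite{Mi}, it is enough to consider one smooth $G$. We have $\sT_{t_j,t_{j+1}}G=G+N^{-\ep}\mathscr A_{t_j/N^2}G+O(N^{-2\ep})$ uniformly. By \eqref{eq:Sigma} and \eqref{eq:onestep},
\[
Y_{t_n}(G)=Y_0(G)+N^{-\ep}\sum_{j<n}Y_{t_j}(\mathscr A_{t_j/N^2}G)+\sum_{j<n}\mathscr M_j(G)+o(1)\ ,
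\]
where the maximum over $n$ of the error tends to zero in probability. The first sum is tight with continuous limits, by \eqref{eq:second}. By Lemma \ref{lem:jump} and Doob's inequality, the second is uniformly within $CL^{-\alpha}+o(1)$, in $L^2$, of a martingale which converges to a continuous one. So the process sampled on the grid is tight, with continuous limits.

It remains to control the times between grid points. We claim that
\begin{equation}\label{eq:incr}
\|Y_{t+s}(G)-Y_t(G)\|_{L^4(\PP)}\prec\sqrt s/N\ ,\qquad1\le s\le\ft\ .
\end{equation}
To prove it, use the preceding results with an arbitrarily small $\ep'<\ep$ in place of $\ep$. By the first claim of Lemma \ref{lem:jump} and the Burkholder--Rosenthal inequality, the martingale part of the increment is at most $N^{C\ep'}\sqrt s/N$. By Proposition \ref{prop:exp}, $P_{s'}J_i$ is a combination of atoms of weight at most $N^{C\ep'}(1+s')^{-1/2}$, up to a negligible term. Then \eqref{eq:duh}, Lemma \ref{lem:atoms} and \eqref{eq:Sigma} give $\fl{P_sX(G)-X(G)}_t\le N^{C\ep'}\sqrt s/N$. This proves \eqref{eq:incr}.

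Similarly $\fl{\cL X(G)}_t\prec N^{-1}$. By Dynkin's formula and Doob's inequality, the oscillation of $Y(G)$ on a time interval of length one is $\prec N^{-1}$ in $L^4$. By dyadic chaining, its oscillation on $[t_j,t_{j+1}]$ is $\prec N^{-\ep/2}$ in $L^4$. The maximum over the $O(N^\ep)$ values of $j$ is then $\prec N^{-\ep/4}$. Hence tightness, and the limits found in Section \ref{sec:mart}, extend from the grid to all times. This proves Theorem \ref{thm:fl}.\qed

\section{Proof of Theorem \ref{thm:ho}}\label{sec:ho}

We have $\mathscr X^{(k)N}_t(G)=\prod_i\mathscr X^{(1)N}_t(g_i)+O(N^{-d})$; see also \cite[Lemma 1]{CS}. Insert $\mathscr X^{(1)N}_t=\E\mathscr X^{(1)N}_t+N^{-d/2}\sY^N_t$ and expand. The terms of degree at least two in $\sY^N$ are $O(N^{-d}\sum_i\sY^N_t(g_i)^2)$. After multiplication by $N^{d/2}$ they tend to zero uniformly in time by Theorem \ref{thm:fl}, and their means tend to zero by \eqref{eq:Sigma}. The linear terms give the first limit.

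For the second, let $z^i_x=N^{-d/2}g_i(x/N)\bar\eta_x$ if $i\le m$, and $z^i_x=N^{-d}g_i(x/N)\eta_x$ if $i>m$. By inclusion--exclusion over the partitions $\mathcal P$ of $\{1,\dots,k\}$,
\[
\mathscr Z^{(k,m)N}_t(G)=\sum_{\mathcal P}\prod_{B\in\mathcal P}(-1)^{|B|-1}(|B|-1)!\sum_x\prod_{i\in B}z^i_x\ .
\]
A singleton contributes $\sY^N_t(g_i)$ or $\mathscr X^{(1)N}_t(g_i)$. A pair $\{i,j\}$ with $i,j\le m$ contributes $-N^{-d}\sum_x(g_ig_j)(x/N)\,\bar\eta_x^2$. Since $\bar\eta_x^2=(1-2\E\eta_x)\eta_x+(\E\eta_x)^2$, Theorem \ref{thm:le} shows that this converges to $-\int g_ig_j\chi(\varrho(t,\cdot))$, uniformly in time. Every other block contributes $O(N^{-d/2})$. Theorem \ref{thm:fl} and the continuous mapping theorem conclude the proof.\qed

\appendix

\section{Correctors}\label{app:cor}

Let $\Lambda$ be a cube centered at the origin. Let $\Lambda^*$ be the set of bonds $\{x,x+e_j\}$ with $x\in\Lambda$, and let $\Lambda^+$ be the set of their endpoints. We use two results of Funaki, Gu and Wang, which hold for some $\gamma_1>0$, uniformly for $\rho$ in compact subsets of $(0,1)$.
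\begin{enumerate}
\item[(H1)] (\cite[Theorem 1.3]{FGW}, with the functions constructed in \cite[\S 6]{FGW}.) For every $n$ there is an $\R^d$-valued function $\psi^n$, independent of $\rho$, supported in $B_n$ and bounded by $Cn^C$, for which \eqref{eq:cond} holds with error $O(n^{-\gamma_1})$.
\item[(H2)] (Convergence of the dual quantity, \cite[\S 5]{FGW}.) If $\Lambda$ has side $m$, then for $q\in\R^d$
\[
\sup_v\frac1{|\Lambda|}\sum_{b\in\Lambda^*}\nu_\rho\big[2\,\pi_b(q\cdot\mathsf X)\,\pi_bv-c_b(\pi_bv)^2\big]\le2\chi(\rho)\,q\cdot D(\rho)^{-1}q+C|q|^2m^{-\gamma_1}\ .
\]
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:cor}]
Let $\Lambda=B_{L/2}$, let $n'$ be a small power of $L$, and let $n$ be a small power of $n'$. Subtract from $\psi^n$ its conditional expectation given the number of particles in $B_{n'}$. Adding one particle changes this conditional expectation by at most $n^C/n'^d$. So the subtraction changes $\Gamma_b$ by at most $n^C/n'$. The resulting function $\tilde\psi$ is neutral and still satisfies \eqref{eq:cond} with error $O(n^{-\gamma_1})$.

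Let $v_i=\mathsf X_i+\sum_y\tau_y\tilde\psi_i$, the sum being over the $y$ with $y+B_{n'+2}\subset\Lambda$, and put $\psi_i=(v_i-\mathsf X_i)/|\Lambda|$. The boundary layer has relative size $O(n'/L)$. Hence \eqref{eq:cond} holds, and
\[
\frac1{|\Lambda|}\sum_{b\in\Lambda^*}\nu_\rho\big[c_b(\pi_bv_i)^2\big]\le2\chi(\rho)D_{ii}(\rho)+Cn^{-\gamma_1}\ .
\]

Let $\cL_\Lambda=\sum_{b\in\Lambda^*}c_b\pi_b$. Let $u_q$ be the solution, with mean zero on each ergodic class, of
\[
\cL_\Lambda u_q=\sum_{b\in\Lambda^*}\pi_b(q\cdot\mathsf X)=|\Lambda|\sum_jq_j\big(\eta^\Lambda-\tau_{e_j}\eta^\Lambda\big)\ .
\]
It is the maximizer in (H2). The spectral gap is at least $cL^{-2}$, and a class has at most $2^{|\Lambda^+|}$ states. So $\cL_\Lambda^{-1}$ has norm at most $L^C$ on bounded functions with mean zero on each class.

The right-hand side above is centered and independent of $v_i-\mathsf X_i$. Therefore
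\[
\sum_{b\in\Lambda^*}\nu_\rho[c_b\,\pi_bv_i\,\pi_bu_q]=\sum_{b\in\Lambda^*}\nu_\rho[\pi_bv_i\,\pi_b(q\cdot\mathsf X)]=2\chi(\rho)|\Lambda|\,q_i\ .
\]
Take $q=D(\rho)e_i$ and $F_{i,b}=|\Lambda|^{-1}c_b\,\pi_b(v_i-u_q)$ for $b\in\Lambda^*$. The identity in \eqref{eq:fd} then holds with $g=D(\rho)\eta^\Lambda$. When we expand the energy of $v_i-u_q$, the leading terms cancel, and we get $L^d\|F_i\|^2\le Cn^{-\gamma_1}$.

For the second version take $q=D(\hat\rho)e_i$, where $\hat\rho$ is the density of $\eta$ in $\Lambda^+$. This density is constant on each class. On each class the energy of $u_q$ is at most $C|q|^2|\Lambda|$. So the change of flux contributes at most $C\nu_\rho[(\hat\rho-\rho)^2]\le CL^{-d}$ to $L^d\|F_i\|^2$. It remains to absorb
\[
\mathsf r_i=\sum_j\Big[D_{ij}(\hat\rho)\big(\eta^\Lambda-\tau_{e_j}\eta^\Lambda\big)-\Phi_{ij}(\eta^\Lambda)+\Phi_{ij}(\tau_{e_j}\eta^\Lambda)\Big]\ .
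\]
This function is neutral on $\Lambda^+$ and bounded by $CL^{-1}\sum_j|\eta^\Lambda-\tau_{e_j}\eta^\Lambda|$. Hence $\|\mathsf r_i\|_2^2\le CL^{-d-3}$. It is the divergence of the flux $F'_b=c_b\pi_b\cL_\Lambda^{-1}\mathsf r_i$, and $L^d\|F'\|^2\le C/L$ by the spectral gap.
\end{proof}

\section{The two-scale identity}\label{app:two}

\begin{proof}[Proof of Lemma \ref{lem:two}]
We use the following consequence of Cauchy--Schwarz. If each Walsh set occurs in at most $n$ of the functions $g_m$, then $\|\sum_mg_m\|_2^2\le n\sum_m\|g_m\|_2^2$.

Apart from a factor $c_b$, each error term below is the product of a monomial and of a centered function supported near a point $x$, and possibly near the bond $b$. After grouping the tuples $\by'$ into sets, a given Walsh set occurs, for a given $b$, in at most $(kL)^C$ terms. Indeed, $x$ must be close to that set, and the rest of the set determines the monomial. This gives the stated bounds for all terms whose coefficients are $\nabla^2\phi$ or $\near\nabla\phi$. It also gives the bound on $\mathsf C\phi$, and the bound on $\mathsf Z\phi$, where the multiplicity is at most $k^2$. The argument does not use the symmetry of the coefficients, so it applies to restricted sums. We write $\simeq$ for equality up to the divergence of a flux which obeys the bound in the lemma.

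For $b=\{z,z+e_j\}$, define $\mathsf G_i^b$ as $\mathsf G_i(z)$, but with $\by'$ only required to avoid $b$. A direct computation gives
\[
\cL I_k\phi=\chi(\rho)^{-1/2}\sum_{z,i}\mathsf G_i^{\{z,z+e_i\}}\,\tau_zJ_i\ .
\]
If $|x-z|\le L$, then $\mathsf G_i^b-\mathsf G_i(x)$ does not depend on the values on $b$. Its coefficients are of the form $\near\nabla\phi$ or, by telescoping from $z$ to $x$, of the form $\nabla^2\phi$. So we may exchange $\mathsf G^b_i$ and $\mathsf G_i(x)$ in front of $\tau_zJ_j$ or of $\xi_z-\xi_{z+e_j}$, both of which are odd under $b$. In particular,
\[
\cL I_k\phi\simeq\chi(\rho)^{-1/2}\sum_{x,i}\mathsf G_i(x)\,\tau_x\bar J_i\ .
\]

No bond meets the supports of both $\mathsf G_i(x)$ and $\tau_x\psi_i$. Hence
\[
\cL\big(\mathsf G_i(x)\tau_x\psi_i\big)=\mathsf G_i(x)\,\tau_x\cL\psi_i+\sum_bc_b\,\tau_x\psi_i\,\pi_b\mathsf G_i(x)\ .
\]
The last sum is a divergence. Its coefficients are $\nabla^2\phi$ if $b$ lies outside $x+B_{2L}$, and $\near\nabla\phi$ if $b$ crosses the boundary of this ball.

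We now insert \eqref{eq:fd} with $g=D(\rho)\eta^\Lambda$. This produces the flux $\sum_{x,i}\mathsf G_i(x)\,\tau_xF_{i,b-x}$. The two factors are independent, and $\sum_b\|F_{i,b}\|_2\le CL^{-\alpha}$. By Young's inequality this flux has norm at most $C\sqrt k\,L^{-\alpha}\|\nabla\phi\|_2$. Exchanging $\mathsf G_i(x)$ and $\mathsf G_i^b$ once more, we obtain
\begin{equation}\label{eq:main}
\cL(I_k\phi+\mathsf C\phi)\simeq\sum_{z,i,j}D_{ij}(\rho)\,\mathsf G_i^{\{z,z+e_j\}}\,(\xi_z-\xi_{z+e_j})\ .
\end{equation}

For a fixed $\by'$, let $\tilde\xi_z=\xi_{z^*}$ if $z\in\by'$, and $\tilde\xi_z=\xi_z$ otherwise. Summation by parts gives
\[
I_k\Delta\phi+\mathsf Z\phi=\frac k{\sqrt{k!}}\sum\nolimits^{\ne}_{\by'}\xi_{\by'}\sum_{z,i,j}D_{ij}(\rho)\,\nabla_i\phi(z,\by')\,(\tilde\xi_z-\tilde\xi_{z+e_j})\ .
\]
The bonds which avoid $\by'$ give the right-hand side of \eqref{eq:main}. Each remaining term is a coefficient $\near\nabla\phi$ times $\xi_Y-\xi_{Y'}$, where $Y'$ is obtained from $Y$ by moving one point near $z$ by at most $2k+1$ steps. This move is a product of $O(k)$ exchanges of neighbors. So $\xi_Y-\xi_{Y'}$ is a sum of $O(k)$ functions $\pm\pi_b\xi_{Y''}$, each odd under its bond. Each pair $(b,Y'')$ arises at most $Ck^C$ times. These terms therefore form a flux with the required bound.
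\end{proof}

\end{document}
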